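\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}

\newcommand{\co}{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\Qo}{Q^{\,\omega}}
\newcommand{\So}{\Sigma^{\omega}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gromov-Hausdorff hyperspaces of surfaces]
{The Gromov-Hausdorff hyperspaces of surfaces with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
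We find the homeomorphism type of the Gromov-Hausdorff space of metrics of curvature $\ge\ka$, together with its subspace of smooth metrics, on every closed surface except the torus, where homogeneity fails. In particular, nonnegatively curved $2$-spheres form a once-punctured Hilbert cube. The same method shows that the Banach-Mazur compactum is a Hilbert cube in every dimension $n\ge 3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a closed connected surface and let $\ka\in\R$. In the terminology of Belegradek~\cite{Be1}, a set of isometry classes of metrics on $N$, topologized by the Gromov-Hausdorff (GH) distance, is a \emph{GH hyperspace of $N$}. We consider three of them:
\[
\M_{\sec>\ka}(N)\subset\M_{\sec\ge\ka}(N)\subset\M_{\mathrm{curv}\ge\ka}(N).
\]
The first two consist of the $C^\infty$ Riemannian metrics with the indicated curvature bound, and the third of all intrinsic metrics of curvature $\ge\ka$ in the sense of Alexandrov. In the theorems below $M=\M_{\mathrm{curv}\ge\ka}(N)$, and $X$ is either of the two smooth hyperspaces. \emph{If $\chi(N)\le 0$ we assume $\ka<0$}, since otherwise $M$ is empty or contains only flat metrics.

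Write $Q=[-1,1]^\omega$ for the Hilbert cube and $\Sigma=\{t\in Q:\sup|t_i|<1\}$ for its radial interior. The countable power $\Qo$ is again a Hilbert cube, and it contains $\So$.

For $N=S^2$ and $\ka=0$, Belegradek~\cite[Theorem 1.4]{Be1} used convex surface theory to show that $M$ and $X$ are absolute retracts, and that the pair $(M,X)$ is locally homeomorphic to $(\Qo,\So)$ near each metric with trivial isometry group. For $\ka>0$ he proved that $X$ is weakly contractible. He asked whether $\M_{\mathrm{curv}\ge 0}(S^2)$ is topologically homogeneous~\cite[Question 1.5]{Be1}. It is, and the whole pair can be identified for every $\ka$.

\begin{thm}\label{thm: sphere}
Let $N$ be $S^2$ or $RP^2$, let $\ka\in\R$, and let $*\in\Qo\setminus\So$. Then some homeomorphism $M\to\Qo\setminus\{*\}$ maps $X$ onto $\So$.
\end{thm}

Among the remaining surfaces there is exactly one for which homogeneity fails. If $\chi(N)<0$, let $\mathfrak M(N)$ be the moduli space of hyperbolic metrics on $N$ up to isometry.

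\begin{thm}\label{thm: other}
Let $\chi(N)\le 0$ and $\ka<0$.
\begin{enumerate}
\item If $N$ is not the torus, then $(M,X)$ is homeomorphic to the pair $(L\times\Qo,L\times\So)$, where $L=\R^2$ for the Klein bottle and $L=\mathfrak M(N)\times[0,1)$ if $\chi(N)<0$.
\item If $N$ is the torus, then a point of $M$ has a $Q$-manifold neighborhood if and only if it is not a flat metric. Neither $M$ nor $X$ is topologically homogeneous.
\end{enumerate}
\end{thm}

The proof also applies to convex bodies. Let $\K_s$ be the space of convex compacta in $\R^n$ with Steiner point at the origin, and let $\B_p\subset\K_s$ consist of the $C^\infty$ bodies of positive Gaussian curvature. The \emph{Banach-Mazur compactum} $BM(n)$ is the space of origin-symmetric convex bodies in $\R^n$ modulo $GL(n)$, that is, the space of isometry classes of $n$-dimensional real normed spaces.

\begin{thm}\label{thm: convex}
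Let $n\ge 3$.
\begin{enumerate}
\item $(\K_s/O(n),\B_p/O(n))$ is homeomorphic to $(\Qo\setminus\{*\},\So)$.
\item $BM(n)$ is homeomorphic to $Q$.
\end{enumerate}
\end{thm}

Here is how these statements relate to earlier work.

Theorems~\ref{thm: sphere}--\ref{thm: other}: Rouyer and V\^\i lcu~\cite{RV} found the connected components of the space of Alexandrov surfaces. Navarro~\cite{Nav} proved contractibility results for nonnegatively curved surfaces other than $S^2$, including $RP^2$. Banakh and Belegradek~\cite{BB} combined uniformization with absorbing sets to study smooth nonnegatively curved metrics in the $C^\gamma$ topologies, without dividing by diffeomorphisms.

Theorem~\ref{thm: convex}(1): For $n\ge3$ this answers Questions (b), (c), (d) of~\cite[Section 1]{Be2} affirmatively. Homogeneity was considered unlikely there, and it does fail for $n=2$, see Section~\ref{sec: remarks}.

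Theorem~\ref{thm: convex}(2): Whether $BM(n)$ is a Hilbert cube is a question usually attributed to Pe\l czy\'nski, see~\cite{Wes}. It is known that $BM(n)$ is an absolute retract~\cite{ABF, An2}, that the complement of the Euclidean point is a $Q$-manifold~\cite{ABR}, and that $BM(2)$ is not a Hilbert cube~\cite{AB, An2}. To our knowledge the question was open for every $n\ge3$.

All these spaces are locally of the form $C/G$, where $C$ is a convex set and $G$ is a compact Lie group. The main difficulty lies at the points with transitive symmetry, such as the round sphere. As in the work of Toru\'nczyk and West~\cite{TW} on the circle, and in~\cite{AB, An2}, the issue is the homotopy type of a deleted neighborhood. Our observation is that the transfer from Oliver's proof of the Conner conjecture makes this neighborhood contractible whenever the maximal torus of $G$ is not transitive.

Section~\ref{sec: surfaces} constructs convex charts for $M$, with conformal geometry in place of convex surface theory. Section~\ref{sec: orbit} studies the spaces $C/G$. The theorems are deduced in Section~\ref{sec: proofs}, and Section~\ref{sec: remarks} comments on the exceptional cases.

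\section{Spaces of Alexandrov surfaces}\label{sec: surfaces}

Call a Riemannian metric $g$ on $N$ \emph{normalized} if it has constant curvature $\pm1$, or is flat of area $1$. Such metrics carry the $C^\infty$ topology. Measures carry the weak topology, and $|\nu|$ is the total mass of $\nu$. For $u\in L^1(N)$ consider the distribution
\[
\Omega=(K_g-\Delta_g u)\,dA_g .
\]
If $\Omega$ is a signed measure whose atoms are all $<2\pi$, then the line element $e^u ds_g$ defines an intrinsic metric $d_{g,u}$ that induces the topology of $N$, see~\cite[Section 7]{Res} and~\cite{CL}. We use the following known results.

\begin{enumerate}
\item[(a)] Any isometry from $d_{g,u}$ to $d_{g',u'}$ is a diffeomorphism $\phi$ such that $\phi^*(e^{2u'}g')=e^{2u}g$, see~\cite{Hub} and~\cite[Section 7]{Res}.

\item[(b)] Let $g_i\to g$ be normalized and $u_i\to u$ in $L^1$. Suppose $\Omega_i=\nu_i-\nu_i'$, where $\nu_i$ and $\nu_i'$ are convergent sequences of nonnegative measures and the atoms of $\lim\nu_i$ are $<2\pi$. Then $d_{g_i,u_i}\to d_{g,u}$ uniformly. This global form of Reshetnyak's theorem is~\cite[Theorems 1.2 and 1.4]{CL}. (There the diameters are scaled to $1$; the scale factors converge because $u_i$ does. One may pass to the orientation cover, and take $g_i=g$ if $\chi(N)>0$.)

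\item[(c)] For a measure $\nu\ge0$ let $w$ be the mean zero solution of $-\Delta_g w=\nu-|\nu|/\area(g)$. If $(g_i,\nu_i)\to(g,\nu)$, then $w_i\to w$ in $L^1$ and the $w_i$ are uniformly bounded below. If moreover the atoms of $\nu$ are $<2\pi$, then $e^{2w_i}\to e^{2w}$ in $L^p$ for some $p>1$. This follows from the logarithmic bound on the Green function and Jensen's inequality, as in~\cite{BrM}.

\item[(d)] A measure on a round $S^2$ is \emph{balanced} if it annihilates the linear functions. A nonnegative measure each of whose atoms carries less than half of the mass has a conformal barycenter in hyperbolic $3$-space, namely the unique minimum point of the averaged Busemann function. The barycenter is continuous and M\"obius equivariant, and it is the origin exactly for balanced measures, see~\cite{DE}.

\item[(e)] If $x_i\to x$ in $M$, then there are homeomorphisms $x_i\to x$ whose additive distortion tends to $0$, by Perelman's stability theorem~\cite{Kap}. The subspace $\M_{\sec\ge\ka}(N)$ is dense in $M$, by stability and~\cite[Lemma 2.4]{IRV}.
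\end{enumerate}

Let $\A$ be the set of pairs $(g,u)$ such that $g$ is normalized, $u$ and $e^{2u}$ are integrable, $\Omega\ge\ka e^{2u}dA_g$, and the atoms of $\Omega$ are $<2\pi$. Each such pair determines a nonnegative measure
\[
\nu=\Omega-\min(\ka,0)\,e^{2u}dA_g .
\]
If $N=S^2$ we also require $\nu$ to be balanced with respect to $g$. In this case $|\nu|\ge4\pi$, so by (d) the requirement can always be met by changing $g$ within its conformal class.

For $\ka\ge0$ the conditions on $u$ are convex. For $\ka<0$ they are not, and we use $\nu$ as the parameter. The next lemma is a version for measures of the classical solution of the prescribed curvature problem in the negative case, compare~\cite{Tro}.

\begin{lem}\label{lem: measures}
Let $\ka<0$. Then $(g,u)\mapsto(g,\nu)$ is a bijection from $\A$ onto the set of pairs in which $\nu\ge0$, $|\nu|>2\pi\chi(N)$, the atoms of $\nu$ are $<2\pi$, and $\nu$ is balanced if $N=S^2$. The function $u$ is smooth if and only if $\nu$ is. If $(g_i,\nu_i)\to(g,\nu)$ in this set, then $u_i\to u$ and $e^{2u_i}\to e^{2u}$ in $L^1$.
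\end{lem}
\begin{proof}
The condition on the mass is necessary because $|\nu|=2\pi\chi(N)+|\ka|\int e^{2u}$. If $u$ and $u'$ yield the same $(g,\nu)$, then Kato's inequality gives $\Delta|u-u'|\ge|\ka|\,|e^{2u}-e^{2u'}|$. Integrating over $N$ we get $u=u'$.

Given $(g,\nu)$, write $u=w+\varphi$ with $w$ as in (c). The equation for $u$ becomes
\[
\Delta\varphi=fe^{2\varphi}-c,\qquad f=|\ka|e^{2w},\qquad c=\frac{|\nu|-2\pi\chi(N)}{\area(g)}>0 .
\]
Here $f\in L^p$ with $p>1$, and $\inf f>0$. Large constants are supersolutions. Let $\bar f$ be the mean of $f$, and let $\psi\in W^{2,p}\subset C^0$ be the mean zero solution of $\Delta\psi=c(f/\bar f-1)$. Then $\psi-l$ is a subsolution for large constants $l$.

For smooth $f$ we therefore get a smooth solution between these barriers. Its $C^0$ norm, and hence its $W^{2,p}$ norm, is bounded in terms of $g$, $\|f\|_{L^p}$, $\inf f$, $c$ and $1/c$. Approximating $f$ in $L^p$ gives a solution with the same bounds in general. By (c) these bounds are uniform along a convergent sequence $(g_i,\nu_i)$. Compactness and uniqueness give $\varphi_i\to\varphi$ in $C^0$, and (c) completes the proof.
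\end{proof}

Topologize $\A$ by $(g,\nu)$ if $\ka<0$, and by $(g,u)$ with $u\in L^1$ if $\ka\ge0$. In both cases a convergent sequence in $\A$ satisfies the hypotheses of (b). Put $\T=\A/\mathrm{Diff}(N)$.

Fix a normalized $g$ and let $G$ be its isometry group. The slice theorem~\cite{Ebi} provides a finite dimensional orthogonal representation $V$ of $G$ and a $G$-equivariant family $\{g_v\}_{v\in V}$ of normalized metrics, with $g_0=g$, that has two properties. Every isometry between members of the family belongs to $G$. Every normalized metric near $g_v$ is the pullback of some $g_{v'}$, with $v'$ near $v$, by a diffeomorphism near the identity. Set
\begin{equation}\label{eq: chart}
C=\begin{cases}
\{(v,\nu): v\in V,\ \nu\text{ is as in Lemma~\ref{lem: measures}}\}&\text{if }\ka<0,\\
\{u:(g,u)\in\A\}&\text{if }\ka\ge0.
\end{cases}
\end{equation}
By the two properties $C/G$ is an open subspace of $\T$, and such subspaces cover $\T$.

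If $\chi(N)>0$, then $V=0$ and $C/G=\T$. On the Klein bottle we take $g_v=e^vdx^2+e^{-v}dy^2$ with $v\in V=\R$. These metrics represent each isometry class of normalized metrics exactly once, and they have a common isometry group, which is one dimensional. So again $C/G=\T$, and $G$ acts trivially on $V$.

\begin{lem}\label{lem: chart}
The set $C$ is convex and locally compact. The smooth metrics of curvature $>\ka$ form a dense convex subset of $C$.
\end{lem}
\begin{proof}
The conditions on atoms, mass and balance are convex, because $\nu$ is an affine function on $C$. So is the inequality $1-\Delta u\ge\ka e^{2u}$ for $\ka\ge0$, and so is its strict version. The conditions on atoms and mass are open. After dropping them we get a set on which $|v|+|\nu|$ is proper if $\ka<0$. If $\ka\ge 0$, the mean of $u$ is proper on the resulting set, by (c) and Fatou's lemma. This gives local compactness.

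For density apply the heat semigroup $e^{t\Delta}$ of $g$, which preserves balance. If $\ka<0$, use the smooth positive measures $e^{t\Delta}\nu+t\,dA_g$. If $\ka\ge0$, use $u_t=e^{t\Delta}u-t$. By Jensen's inequality $1-\Delta u_t=e^{t\Delta}\nu\ge\ka e^{2t}e^{2u_t}$, and $e^{t\Delta}\nu>0$. Hence the curvature is $>\ka$.
\end{proof}

\begin{lem}\label{lem: compactness}
Let $h_i$ be smooth metrics of curvature $\ge\ka$ whose isometry classes converge in $M$. Then a subsequence of $h_i$ converges in $\T$.
\end{lem}
\begin{proof}
There is no collapse, so the areas and diameters of $h_i$ lie in a compact subset of $(0,\infty)$. Write $h_i=e^{2u_i}g_i$ with $g_i$ normalized, ignoring balance for now, and let $\nu_i$ be the associated measures. Their masses are bounded.

\emph{Step 1: curvature does not concentrate.} We find $\rho,\de>0$ such that $\nu_i(B_\rho)\le2\pi-\de$ for all $i$ and all $h_i$-balls $B_\rho$. By volume comparison $c_1t^2\le\area(B_t)\le c_2t^2$ for small $t$, uniformly in $i$ and in the center. The Fiala-Hartman inequality~\cite{Har}, \cite[Chapter 4]{SST} says that for almost all $s$ below the maximal distance from the center
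\[
\mathrm{length}(\partial B_s)\le\int_0^s\bigl(2\pi-\Omega_i(B_t)\bigr)\,dt .
\]
If $\nu_i(B_\rho)>2\pi-\de$, integration yields $c_1R^2\le2\pi\rho R+\de R^2+c_3R^4$ for all small $R$. This is false if we first choose $R$ small, and then $\rho$ and $\de$ small.

\emph{Step 2: the conformal structures subconverge.} By (e) and the Schoenflies theorem, for each $\rho>0$ there is $l>0$ such that, for large $i$, every simple closed curve of $h_i$-length $<l$ bounds a disk of $h_i$-diameter $<\rho$. By the Cauchy-Schwarz inequality, an annulus of conformal modulus $m$ contains a core circle of $h_i$-length at most $(\area(h_i)/m)^{1/2}$. So the moduli of essential annuli are bounded.

If $\chi(N)\le0$, it follows that the systoles of $g_i$ are bounded below, since a short closed geodesic has a collar containing an essential annulus of large modulus. By the compactness theorems of Mahler and Mumford~\cite{Mum}, we may pull back by diffeomorphisms and pass to a subsequence so that $g_i\to g$. If $\chi(N)>0$, we may take $g_i=g$. On $S^2$ we also use M\"obius maps to arrange that three fixed points are at mutual $h_i$-distance at least $\mathrm{diam}(h_i)/2$. We decrease $\rho$ so that it is smaller than all these numbers.

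\emph{Step 3: the limit has small atoms.} We may assume that $\nu_i\to\nu$. Let $p\in N$ and let $s$ be small. The $g$-annulus about $p$ with radii $s$ and $\sqrt s$ has large $g_i$-modulus. So it contains a core circle that bounds a disk of $h_i$-diameter $<\rho$.

This disk is the side of the circle that contains $p$. Indeed, if $N\ne S^2$ the other side is not a disk, and if $N=S^2$ the other side contains two of the three fixed points. By Step 1, $\nu_i(B_g(p,s))\le2\pi-\de$ for large $i$. Therefore $\nu(\{p\})\le 2\pi-\de$.

On $S^2$ we now use (d) to balance the $\nu_i$ by a convergent sequence of M\"obius maps. If $\ka<0$, then $|\nu|>2\pi\chi(N)$ by the lower area bound, and $(g_i,\nu_i)$ converges in $\A$. If $\ka\ge0$, then $u_i=w_i+\text{const}$. The constants are bounded by (c) and the area bounds, so $u_i$ subconverges in $\A$.
\end{proof}

\begin{prop}\label{prop: model}
The map $\pi(g,u)=d_{g,u}$ induces a homeomorphism $\T\to M$. A point of $C$ represents a smooth metric if and only if the corresponding $u$, or equivalently $\nu$, is smooth.
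\end{prop}
\begin{proof}
By (b) the map $\pi$ is continuous. By Lemma~\ref{lem: chart} each $d_{g,u}$ is a uniform limit of smooth metrics of curvature $>\ka$, so it lies in $M$.

Injectivity on $\T$ follows from (a) and the uniqueness of the normalized metric in a conformal class. On $S^2$ we use instead that, by (d), a M\"obius map between balanced measures is an isometry. Thus $\T$ is Hausdorff. It is locally compact and second countable, hence metrizable.

Suppose that $\pi(t_i)$ converges. Choose smooth $t_i'$ such that the distance from $t_i$ to $t_i'$ tends to $0$ both in $\T$ and in $M$. By Lemma~\ref{lem: compactness} the sequence $t_i'$ subconverges, and hence so does $t_i$. So $\pi$ is a closed embedding. Its image contains all smooth metrics by uniformization, and they are dense by (e). The last assertion follows from (a) and Lemma~\ref{lem: measures}.
\end{proof}

\section{Orbit spaces of convex sets}\label{sec: orbit}

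A closed subset of an absolute neighborhood retract (ANR) is a \emph{$Z$-set} if maps from $Q$ can be approximated by maps that avoid it. Equivalently, its complement is \emph{homotopy dense}, which means that some homotopy starting at the identity moves the space into the complement at all positive times. A \emph{$Z$-embedding} is an embedding onto a $Z$-set.

A subset $X$ of a $Q$-manifold $M$ is an \emph{absorber} if it is $F_{\sigma\de}$, lies in a countable union of $Z$-sets, and is \emph{strongly universal}. The last condition means the following. Let $A\subset Q$ be $F_{\sigma\de}$, let $B\subset Q$ be closed, and let $f\co Q\to M$ restrict to a $Z$-embedding of $B$. Then $f$ can be approximated by $Z$-embeddings $\bar f$ with $\bar f|_B=f|_B$ and $\bar f^{-1}(X)\setminus B=A\setminus B$.

We need these standard results.
\begin{enumerate}
\item[(T1)] A locally compact ANR is a $Q$-manifold if, for each $k$, any two maps of the $k$-cube into it can be approximated by maps with disjoint images~\cite{To2}.
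\item[(T2)] A closed subset $F$ of an ANR is a $Z$-set if each point of $F$ has arbitrarily small open neighborhoods $W$ such that $W$ and $W\setminus F$ are contractible~\cite{EK}, \cite[Section 2]{To1}.
\item[(T3)] Any two absorbers in a $Q$-manifold are ambiently homeomorphic. The set $\So$ is an absorber in $\Qo\setminus\{*\}$, and $L\times\So$ is an absorber in $L\times\Qo$ for every locally compact ANR $L$. Being an absorber is a local property. See~\cite{BGM} and~\cite[Section 1.7]{BRZ}. (For locality, cover $Q$ by finitely many compacta that are mapped into charts, and adjoin them to $B$ one at a time.)
\end{enumerate}

Let a compact Lie group $G$ act by isometries on a closed connected Riemannian manifold $S$ of positive dimension, and orthogonally on a finite dimensional space $V$. Let $E_j$ be the eigenspaces of $-\Delta_S$, with eigenvalues $\lambda_j$. We allow finitely many of them to be omitted. Let $E^s$ be the completion of $E^{\fin}=V\oplus\bigoplus_jE_j$ in the Sobolev norm
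\[
\|x\|_s^2=|x_V|^2+\sum_j(1+\lambda_j)^s\|x_j\|_{L^2}^2 ,
\]
and let $E^\infty=\bigcap_sE^s$. Call a pair of nonempty $G$-invariant convex sets $U\subset C\subset E^{-2}$ \emph{admissible} if $C$ is locally compact, $U$ is dense in $C$, and $U$ is an open subset of $E^r$ for some $r\ge0$. Here $C$ has the metric of $E^{-2}$, and $C/G$ has the induced metric $d$.

If $G$ is transitive on $S$, let $F$ be the set of points of $C$ whose $S$-component is a constant function. Otherwise let $F=\emptyset$. Then $F$ is closed and invariant, $F\subset E^{\fin}$, and no point of $C\setminus F$ has a stabilizer that is transitive on $S$.

\begin{thm}\label{thm: orbit}
Let $(C,U)$ be admissible, and let $X$ be $(C\cap E^\infty)/G$ or $(U\cap E^\infty)/G$.
\begin{enumerate}
\item $C/G$ is a locally compact absolute retract, $X$ is homotopy dense in it, and $(C\setminus F)/G$ is a $Q$-manifold.
\item Suppose that $G$ is not transitive on $S$, or that $V=0$ and a maximal torus of $G$ is not transitive on $S$. Then $C/G$ is a $Q$-manifold and $X$ is an absorber in it.
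\item Suppose that $V=0$, the constants are omitted, $S$ is a flat torus of dimension $1$ or $2$, and $G=S\rtimes\{\pm1\}$. Then $F=\{0\}$, and the rational local homology of $C/G$ at $0$ is nonzero.
\end{enumerate}
\end{thm}

Since $C$ is convex and locally compact, each compact subset of $C$ lies in a compact convex subset of $C$. So Dugundji's theorem and averaging over $G$ show that $C$ is a $G$-equivariant absolute retract. Consequently $C/G$ is an absolute retract~\cite{An1}, and every invariant open subset of $C$ is $G$-homotopy equivalent to a $G$-CW complex~\cite{AE}.

We shall often use a simple remark. If a closed subgroup $H\le G$ is not transitive on $S$, then $S/H$ is a nondegenerate continuum. Hence the $H$-invariant functions form an infinite dimensional space, and \emph{infinitely many $E_j$ contain nonzero $H$-fixed vectors}.

\begin{lem}\label{lem: smoothing}
Let $Y$ be a locally compact separable metric $G$-space, $f\co Y\to C$ a $G$-map, and $\e\co Y\to(0,\infty)$ an invariant continuous function. Then there is a $G$-map $\theta\co Y\to U\cap E^{\fin}$, continuous into $E^r$, with $\|\theta-f\|_{-2}<\e$.
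\end{lem}
\begin{proof}
The convex set $U\cap E^{\fin}$ is dense in $C$. So a locally finite partition of unity gives a map $\theta_0$ with all the required properties except equivariance. It sends each compact set into a finite dimensional invariant subspace. Put $\theta(y)=\int_G\gamma^{-1}\theta_0(\gamma y)\,d\gamma$.
\end{proof}

Taking $Y=C\times(0,1]$ and $\e(x,t)=t$, we see that $(U\cap E^{\fin})/G$ is homotopy dense in $C/G$. In particular, so is $X$.

\begin{lem}\label{lem: contraction}
Let $W\subset C$ be a nonempty, open, convex, invariant subset, and let $H\le G$ be a closed subgroup that is not transitive on $S$. Then $Y=W\setminus F$ is $H$-equivariantly contractible.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem: smoothing} to the inclusion $Y\to C$, with $\e(y)$ smaller than the distance from $y$ to $C\setminus Y$. The segment from $y$ to $\theta(y)$ then lies in $Y$.

By averaging, $W\cap U\cap E^{\fin}$ contains a $G$-fixed point. Adding to it a small $H$-fixed element of $E^r\setminus E^{\fin}$, we get an $H$-fixed point $x\in W\setminus E^{\fin}$. The segment from $\theta(y)$ to $x$ lies in $W$ and meets $E^{\fin}$ only at $\theta(y)$. So it misses $F$, and the two segments define the contraction.
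\end{proof}

The next lemma is the key point. It rests on the \emph{Oliver transfer}~\cite{Oli, LMM}: for every $G$-CW complex $Y$, closed subgroup $H\le G$, and abelian group $\Lambda$, there is a homomorphism
\[
H^k(Y/H;\Lambda)\to H^k(Y/G;\Lambda)
\]
whose composite with the natural map $H^k(Y/G;\Lambda)\to H^k(Y/H;\Lambda)$ is multiplication by $\chi(G/H)$.

\begin{lem}\label{lem: Zset}
Under the assumptions of Theorem~\ref{thm: orbit}(2), $F/G$ is a $Z$-set in $C/G$.
\end{lem}
\begin{proof}
We may assume that $G$ is transitive and $V=0$, so that $G$ fixes $F$ pointwise. Let $W$ be an open ball in $C$ centered at a point of $F$, and let $Y=W\setminus F$. Then $W/G$ is contractible. By (T2) it suffices to show that $Y/G$ is contractible.

Let $H$ be the normalizer in $G$ of a maximal torus. The manifold $G/H$ is connected and $\chi(G/H)=1$. The identity component of $H$ is the torus and $S$ is connected, so $H$ is not transitive on $S$. By Lemma~\ref{lem: contraction}, both $Y$ and $Y/H$ are contractible, and $Y^H\neq\emptyset$.

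Since $Y$ has the $G$-homotopy type of a $G$-CW complex, the transfer shows that $H^k(Y/G;\Lambda)$ injects into $H^k(Y/H;\Lambda)$ for all $k$ and $\Lambda$. Thus $Y/G$ is acyclic. The orbit of a point of $Y^H$ is connected, so $\pi_1(Y)\to\pi_1(Y/G)$ is onto~\cite[Corollary II.6.3]{Bre}. Being a simply connected acyclic ANR, $Y/G$ is contractible.
\end{proof}

Away from $F$ we can record arbitrary data in the norms of high frequency components. These norms are $G$-invariant, so the data survive in the orbit space.

\begin{lem}\label{lem: coding}
Let $D$ be a locally compact separable metric space and let $A\subset D$ be $F_{\sigma\de}$. Let $f\co D\to(C\setminus F)/G$ and $\e\co D\to(0,\infty)$ be continuous. Then there is a continuous injection $\bar f\co D\to C/G$ with image in $(U\setminus E^{\fin})/G$ such that $d(\bar f,f)<\e$ and $\bar f^{-1}(X)=A$. If $A=\emptyset$, we can arrange that the image misses $E^{r+2}/G$.
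\end{lem}
\begin{proof}
Let $Y=\{(z,x)\in D\times C: f(z)=Gx\}$. This is a locally compact $G$-space with $Y/G=D$, and none of its stabilizers is transitive on $S$. Let $Y_1\subset Y_2\subset\cdots$ be an exhaustion of $Y$ by invariant compacta.

\emph{Step 1: equivariant vectors.} Given $i$, $s$ and $m$, we construct a finite sum $W$ of eigenspaces with eigenvalues $>m$, and a $G$-map $\psi\co Y\to W$ such that $\|\psi\|_s\le1$, with equality on $Y_i$.

By the slice theorem~\cite[Section II.5]{Bre}, $Y_i$ is covered by finitely many invariant open sets $O_\alpha$ that map equivariantly to orbits $G/H_\alpha$ of $Y$. Choose distinct eigenspaces with eigenvalues $>m$, one for each $\alpha$, that contain nonzero $H_\alpha$-fixed vectors. These vectors define nowhere zero $G$-maps on the sets $O_\alpha$. Cut them off by invariant functions and add them, to get a $G$-map $\psi'$ on $Y$ with $c=\min_{Y_i}\|\psi'\|_s>0$. Put $\psi=\psi'/\max(c,\|\psi'\|_s)$.

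\emph{Step 2: coefficients.} Write $A=\bigcap_{k\ge1}A_k$, where each $A_k$ is $F_\sigma$. If $A=\emptyset$, take $A_1=\emptyset$. For each $k$ there is a sequence of continuous functions $b_{kl}\co D\to[0,1]$ with the following property. At a point of $A_k$ only finitely many of them are nonzero, and at any other point infinitely many of them equal $1$.

To see this, write $D\setminus A_k$ as a decreasing intersection of open sets. For each of these open sets take a point-finite sequence of continuous functions that vanish outside it and whose maximum on it is identically $1$. List all these functions in one sequence.

Now define functions $a_i\co D\to[0,1]$ and integers $k_i\ge1$. Identify the even indices $i$ with the pairs $(k,l)$, and put $a_i=b_{kl}$ and $k_i=k$. For odd $i$ put $k_i=i$, and let $a_i$ run through a countable family of continuous functions that separates points and contains the constant $1$, each member occurring infinitely often.

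\emph{Step 3: the map.} By Step 1 there are $G$-maps $\psi_i\co Y\to W_i$, where the $W_i$ are mutually orthogonal finite sums of eigenspaces with eigenvalues $>4^i$, such that $\|\psi_i\|_{r+k_i}\le2^{-i}$, with equality on $Y_i$. It follows that $\|\psi_i\|_{r+k_i+1}\ge1$ on $Y_i$.

Let $\theta$ approximate the projection $Y\to C$ within $\e/2$, as in Lemma~\ref{lem: smoothing}. Choose a continuous function $0<\de<\e/2$ on $D$ such that the closed $E^r$-ball of radius $\de(z)$ about $\theta(z,x)$ lies in $U$. For $y=(z,x)$ put
\[
\tilde f(y)=\theta(y)+\de(z)\sum_{i\ge1}a_i(z)\,\psi_i(y).
\]
The series converges uniformly in $E^r$. So $\tilde f$ is a continuous $G$-map into $U$, and it descends to a map $\bar f$ with $d(\bar f,f)<\e$.

Fix $y$. For large odd $i$, the $W_i$-component of $\tilde f(y)$ has $E^{r+i}$-norm $2^{-i}\de(z)a_i(z)$. Hence $\tilde f(y)\notin E^{\fin}$. Moreover the orbit of $\tilde f(y)$ determines $\de(z)$ and then $z$, so $\bar f$ is injective.

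If $z\in A$, then for each $k$ only finitely many terms with $k_i\le k$ are nonzero, and the remaining terms converge in $E^{r+k}$. Thus $\tilde f(y)\in U\cap E^\infty$. If $z\notin A_k$, then infinitely many mutually orthogonal components of $\tilde f(y)$ have $E^{r+k+1}$-norm at least $\de(z)$. Thus $\tilde f(y)\notin E^{r+k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: orbit}]
(1) It only remains to apply (T1) and Lemma~\ref{lem: coding}, with $D$ the disjoint union of two cubes.

(2) By Lemma~\ref{lem: Zset}, maps of cubes into $C/G$ can first be pushed off $F/G$. So the same argument shows that $C/G$ is a $Q$-manifold.

Closed balls of $E^s$ are compact in $E^{-2}$ for $s\ge0$. Hence $U$ and each such $E^s$ are $\sigma$-compact in $E^{-2}$, and $X$ is $F_{\sigma\de}$. The closed sets $\{x\in C:\|x\|_{r+2}\le m\}/G$, $m\ge1$, cover $X$. They are $Z$-sets by Lemma~\ref{lem: Zset} and the last sentence of Lemma~\ref{lem: coding}.

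Let $f,A,B$ be as in the definition of strong universality. Since $f(B)\cup F/G$ is a $Z$-set, after a small homotopy relative to $B$ we may assume that $f(Q\setminus B)$ misses it. Apply Lemma~\ref{lem: coding} on $D=Q\setminus B$, with $\e(z)$ small and less than $d(f(z),f(B))$, and extend the resulting map by $f|_B$. This gives an embedding $\bar f$ of $Q$ with $\bar f^{-1}(X)\setminus B=A\setminus B$. Compact subsets of $\bar f(Q\setminus B)$ miss the homotopy dense set $(U\cap E^{\fin})/G$, so they are $Z$-sets. Thus the compactum $\bar f(Q)$ is a countable union of $Z$-sets, and hence a $Z$-set.

(3) We use rational homology. Let $Y$ be a $G$-CW complex that is $G$-homotopy equivalent to $C\setminus\{0\}$. Since $C/G$ is contractible, we must show that $Y/G$ is not acyclic. By Lemma~\ref{lem: contraction}, $Y^H$ is contractible whenever $H$ is not transitive, and otherwise it is empty. Write $Y_{hG}$ for the Borel construction. The map $Y_{hG}\to Y/G$ induces an isomorphism on homology relative to any invariant subcomplex outside of which the stabilizers are finite.

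If $\dim S=1$, all stabilizers are finite, so $H_4(Y/G)=H_4(BO(2))=\QQ$.

Let $\dim S=2$. The points with infinite stabilizer form the subcomplex $Y'=\bigsqcup_\Gamma Y^\Gamma$, where $\Gamma$ runs over the circle subgroups of $S$. Each $\Gamma$ is normal in $G$, and $G/\Gamma\cong O(2)$ acts on the contractible space $Y^\Gamma$ with finite stabilizers. Therefore
\[
H_4(Y^\Gamma/G)=\QQ,\qquad H_4\bigl((Y^\Gamma)_{hG}\bigr)\cong H_4(Y_{hG})=H_4(BG)=\QQ^3,
\]
where the isomorphism is induced by inclusion.

Suppose that $H_5(Y/G)=0$. Then the composite
\[
H_5(Y_{hG},Y'_{hG})\cong H_5(Y/G,Y'/G)\to H_4(Y'/G)
\]
is injective. So the kernel of $H_4(Y'_{hG})\to H_4(Y_{hG})$ injects into $H_4(Y'/G)$. But the summands of two distinct circles contribute a $3$-dimensional subspace to this kernel, and its image lies in a $2$-dimensional subspace of $H_4(Y'/G)$. This is a contradiction.
\end{proof}

\section{Proofs of main results}\label{sec: proofs}

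The following facts about $Q$-manifolds are in~\cite{Cha}. The product of a locally compact ANR with $Q$ is a $Q$-manifold. A compact contractible $Q$-manifold is homeomorphic to $Q$, and $Q\setminus\{\mathrm{point}\}\cong Q\times[0,1)$. Homotopy equivalent $Z$-sets in $Q$ have homeomorphic complements. Homotopy equivalent $Q$-manifolds become homeomorphic after multiplication by $[0,1)$. Two $Q$-manifolds are homeomorphic if there is a proper cell-like surjection between them. These facts give a criterion that we use three times.

\begin{lem}\label{lem: stable}
Let $M$ be a $Q$-manifold that is homotopy equivalent to a locally compact ANR $L_0$. If there is a proper surjection $M\times[0,\infty)\to M$ whose fibers are arcs or points, then $M\cong L_0\times[0,1)\times Q$.\qed
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm: sphere} and Theorem~\ref{thm: other}(1)]
Consider a chart~\eqref{eq: chart}. Take $S=(N,g)$, omit the linear functions if $N=S^2$, and identify measures with distributions by means of $dA_g$. For $\ka\ge0$, balance means that $u$ is orthogonal to the linear functions. So $C\subset E^{-2}$ in all cases. The topology of $C$ is that of $E^{-2}$, because the proper functions in the proof of Lemma~\ref{lem: chart} are continuous on $E^{-2}$.

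Let $U$ consist of the elements of $C\cap E^4$ with $\nu>0$ if $\ka<0$, and with $1-\Delta u>\ka e^{2u}$ if $\ka\ge0$. Since $H^4(N)\subset C^2(N)$, the set $U$ is open in $E^4$. By Lemma~\ref{lem: chart} the pair $(C,U)$ is admissible. By Proposition~\ref{prop: model}, the two sets $X$ of Theorem~\ref{thm: orbit} are the traces of the two smooth hyperspaces on the chart.

If $\chi(N)<0$ or $N$ is the Klein bottle, then $\dim G\le1$, so $G$ is not transitive. If $\chi(N)>0$, then $V=0$ and the maximal torus is a circle. So Theorem~\ref{thm: orbit}(2) applies in every chart, and $X$ is an absorber in the $Q$-manifold $M$. By (T3) it remains to find the homeomorphism type of $M$.

\emph{The case $\chi(N)<0$.} Scaling $\nu$ to zero deformation retracts $M$ onto $\mathfrak M(N)$. The latter is locally of the form $V/G$, and hence is a locally compact ANR. The map $(g,\nu,t)\mapsto(g,\nu+t\,dA_g)$ induces a surjection $M\times[0,\infty)\to M$. It is proper: if the images converge, then $t$ stays bounded, and subtracting $t\,dA_g$ does not change the atoms. The fiber over $(g,\nu)$ is parametrized by the compact interval $\{t\ge0:\nu\ge t\,dA_g\}$. So Lemma~\ref{lem: stable} gives $M\cong\mathfrak M(N)\times[0,1)\times Q$.

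\emph{The case $\ka>0$.} Here $M=C/G$ is contractible, and we use the map $(u,t)\mapsto u-t$. It is proper because the inequality $\ka\int e^{2u}\le2\pi\chi(N)$ bounds the mean of $u$ from above, and adding a constant to $u$ does not change $\nu$. Its fibers are arcs or points. So $M\cong Q\times[0,1)$.

In the remaining cases $N$ is $S^2$, $RP^2$, or the Klein bottle. Put $c=2\pi\chi(N)$. Let $P$ be the set of probability measures on $N$, balanced if $N=S^2$. After subtracting the uniform measure and omitting the constants, $P$ and its positive elements of class $H^4$ form an admissible pair. Since $P$ is compact, Theorem~\ref{thm: orbit} gives $P/G\cong Q$.

Let $a(p)$ be the mass of the largest atom of $p\in P$. This function is upper semicontinuous. If $c>0$, then $c\,a(p)\ge2\pi$ holds on exactly one orbit $q\in P/G$. On $RP^2$ it consists of the Dirac masses, and on $S^2$ it consists of the averages of two antipodal Dirac masses.

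\emph{The case $\ka=0$.} The function $u$ is determined by its mean and by $\nu$, and $|\nu|=c$. By (c),
\[
M\cong\R\times\bigl((P/G)\setminus\{q\}\bigr)\cong\R\times Q\times[0,1)\cong Q\times[0,1).
\]

\emph{The case $\ka<0$ and $\chi(N)\ge0$.} Write $\nu=mp$ with $p\in P$. Then $M$ is the product of $V$ with the complement of $Z_0\cup Z_1$ in the Hilbert cube $[c,\infty]\times P/G$, where
\[
Z_0=\{m=c\},\qquad Z_1=\{m=\infty\}\cup\{m\,a(p)\ge2\pi\}.
\]
The union $Z_0\cup Z_1$ is closed. It is a $Z$-set, as one sees by smoothing $p$ and pushing $m$ into $(c,\infty)$. The set $Z_0$ is a Hilbert cube, and $Z_1$ is contractible, since increasing $m$ deforms it to $\{\infty\}\times P/G$.

If $c>0$, then $Z_0\cap Z_1$ is the single point $(c,q)$, and $Z_0$ strongly deformation retracts to this point. So $Z_0\cup Z_1$ is contractible, and $M\cong Q\setminus\{\mathrm{point}\}$. For the Klein bottle $Z_0$ and $Z_1$ are disjoint. So the complement of their union is homeomorphic to the complement of $Q\times\{0,1\}$ in $Q\times[0,1]$. Since $V=\R$, we get $M\cong\R^2\times Q$.
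\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: other}(2)]
The charts are admissible as before, and now $F$ is the set of flat metrics. So the non-flat metrics form a $Q$-manifold by Theorem~\ref{thm: orbit}(1).

For a dense set of flat metrics, $G=T^2\rtimes\{\pm1\}$, and this group acts trivially on $V=\R^2$. Near such a metric $x$, the space $M$ coincides with $V\times(0,\infty)\times P/G$, where $P$ is the set of probability measures and $x$ corresponds to the uniform one. By Theorem~\ref{thm: orbit}(3) and the K\"unneth formula, $H_*(M,M\setminus\{x\};\QQ)\ne0$. The local homology of a $Q$-manifold vanishes, so $x$ has no $Q$-manifold neighborhood. Having such a neighborhood is an open condition, so no flat metric has one.

Finally, $X$ contains $x$ as well as non-flat metrics, and it is homotopy dense in each chart. So at each of its points $X$ has the same local homology as $M$. Hence neither space is homogeneous.
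\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: convex}]
We represent convex compacta $K$ by their support functions $h_K$ on $S^{n-1}$, see~\cite{Sch}. For $n\ge3$ a maximal torus of $G=O(n)$ has dimension $\lfloor n/2\rfloor<n-1$. So it is transitive on neither $S^{n-1}$ nor $RP^{n-1}$.

(1) Take $S=S^{n-1}$ and $V=0$, omit the linear functions, and let $C=\K_s$. The mean of $h_K$ is a proper function on $\K_s$. Hence $C$ is locally compact, and its topology is that of $E^{-2}$. Let $U$ be the set of $h\in E^{n+2}$ for which $\nabla^2h+h\,g_S$ is positive definite. Then $U\cap E^\infty=\B_p$. The heat operator is an average of rotations, so $e^{t\Delta}h+t\in U$ for $h\in C$ and $t>0$. Thus $(C,U)$ is admissible.

By Theorem~\ref{thm: orbit}, $\K_s/O(n)$ is a contractible $Q$-manifold and $\B_p/O(n)$ is an absorber in it. Now apply Lemma~\ref{lem: stable} to the map $(h,t)\mapsto h+t$, and then use (T3).

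(2) Let $C$ be the set of even support functions that have mean $1$ and are orthogonal to the spherical harmonics of degree $2$. It is compact and convex. Subtract $1$, take $S=RP^{n-1}$, and omit the harmonics of degrees $0$ and $2$. Then $C$ and its positively curved elements of class $H^{n+2}$ form an admissible pair; for density use $(1-t)e^{t\Delta}h+t$. So $C/O(n)\cong Q$ by Theorem~\ref{thm: orbit}.

It remains to check that $C/O(n)\cong BM(n)$. The set $C$ describes the minimal mean width position of Giannopoulos and Milman~\cite{GM}, and we recall the argument. Let $\gamma$ be the standard Gaussian measure. For an origin-symmetric convex compactum $K$ and a matrix $A$, put
\[
\Phi_K(A)=\int_{\R^n} h_K(Ax)\,d\gamma(x).
\]
This function is convex and homogeneous in $A$, and $\Phi_{A^{\top}K}(B)=\Phi_K(AB)$. A change of variables shows that it is smooth on $GL(n)$, and that its derivative at the identity $I$ in a symmetric direction $B$ is
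\[
\int h_K(x)\bigl(\langle Bx,x\rangle-\tr B\bigr)\,d\gamma(x).
\]
This vanishes for all traceless $B$ exactly when $h_K$ is orthogonal to the harmonics of degree $2$. In that case convexity and homogeneity give
\begin{equation}\label{eq: trace}
\Phi_K(A)\ge\Phi_K(I)\,\frac{\tr A}{n}\qquad\text{for all symmetric }A.
\end{equation}
Taking for $A$ the rank one orthogonal projections, we see that every $K\in C$ has nonempty interior.

If $K$ is a body, then $\Phi_K$ is a norm, so it attains a minimum on $\{|\det A|=1\}$. Hence some linear image of $K$ lies in $C$. If $K\in C$, then~\eqref{eq: trace} shows that $I$ is the only minimum point of $\Phi_K$ among positive definite matrices of determinant $1$. By polar decomposition, any two linearly equivalent members of $C$ are therefore orthogonally equivalent. So $C/O(n)\to BM(n)$ is a continuous bijection from a compact space to a Hausdorff space, and hence a homeomorphism.
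\end{proof}

\section{Remarks on the exceptional cases}\label{sec: remarks}

The restriction $n\ge3$ in Theorem~\ref{thm: convex} is sharp. Near the unit disk, $\K_s/O(2)$ is the product of a line with the orbit space of the convex compacta of fixed mean width. By Theorem~\ref{thm: orbit}(3) it has nonzero local homology there, so neither $\K_s/O(2)$ nor $\B_p/O(2)$ is homogeneous. The same argument recovers the theorem of~\cite{AB, An2} that $BM(2)$ is not a Hilbert cube. The disk, the Euclidean plane and the flat tori are singular points for one and the same reason: in each case a torus of symmetries acts transitively on $S$.

For the torus we have located the singular points of $M$, but we do not offer a model for the whole space.

Finally, Theorem~\ref{thm: sphere} is consistent with the fact that the metrics without symmetry are not homotopy dense in $\M_{\mathrm{curv}\ge0}(S^2)$, proved in~\cite[Theorem 1.4(8)]{Be1}. Lemma~\ref{lem: Zset} says that a family of isometry classes can always be pushed off the round ones. By Belegradek's result, some families cannot be pushed off all the symmetric ones.

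\small
\begin{thebibliography}{LMM}

\bibitem[AB]{AB} S.~M. Ageev and S.~A. Bogatyi, \emph{The Banach-Mazur compactum is not homeomorphic to the Hilbert cube}, Russian Math. Surveys 53 (1998).

\bibitem[ABF]{ABF} S.~M. Ageev, S.~A. Bogatyi and P. Fabel, \emph{The Banach-Mazur compactum $Q(n)$ is an AR}, Vestnik Moskov. Univ. Ser. I Mat. Mekh. (1998).

\bibitem[ABR]{ABR} S.~M. Ageev, S.~A. Bogatyi and D. Repov\v s, \emph{The Banach-Mazur compactum is the Alexandroff compactification of a Hilbert cube manifold}, Math. Notes 76 (2004).

\bibitem[An1]{An1} S.~A. Antonyan, \emph{Retraction properties of an orbit space}, Math. USSR-Sb. 65 (1990); and \emph{Compact group actions on equivariant absolute neighborhood retracts and their orbit spaces}, Topology Appl. 158 (2011).

\bibitem[An2]{An2} S.~A. Antonyan, \emph{The topology of the Banach-Mazur compactum}, Fund. Math. 166 (2000), 209--232.

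\bibitem[AE]{AE} S.~A. Antonyan and E. Elfving, \emph{The equivariant homotopy type of $G$-ANR's for compact group actions}, Manuscripta Math. 124 (2007).

\bibitem[BGM]{BGM} J. Baars, H. Gladdines and J. van Mill, \emph{Absorbing systems in infinite-dimensional manifolds}, Topology Appl. 50 (1993), 147--182.

\bibitem[BB]{BB} T. Banakh and I. Belegradek, \emph{Spaces of nonnegatively curved surfaces}, arXiv:1510.07269.

\bibitem[BRZ]{BRZ} T. Banakh, T. Radul and M. Zarichnyi, \emph{Absorbing sets in infinite-dimensional manifolds}, VNTL, Lviv, 1996.

\bibitem[Be1]{Be1} I. Belegradek, \emph{The Gromov-Hausdorff hyperspace of nonnegatively curved $2$-spheres}, arXiv:1705.01223.

\bibitem[Be2]{Be2} I. Belegradek, \emph{Hyperspaces of smooth convex bodies up to congruence}, arXiv:1705.01220.

\bibitem[Bre]{Bre} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

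\bibitem[BrM]{BrM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).

\bibitem[Cha]{Cha} T.~A. Chapman, \emph{Lectures on Hilbert cube manifolds}, CBMS Regional Conf. Ser. 28, Amer. Math. Soc., 1976.

\bibitem[CL]{CL} J. Chen and Y. Li, \emph{Uniform convergence of metrics on Alexandrov surfaces with bounded integral curvature}, arXiv:2208.05620.

\bibitem[DE]{DE} A. Douady and C.~J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[Ebi]{Ebi} D.~G. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15, Amer. Math. Soc., 1970.

\bibitem[EK]{EK} J. Eells and N.~H. Kuiper, \emph{Homotopy negligible subsets}, Compositio Math. 21 (1969).

\bibitem[GM]{GM} A.~A. Giannopoulos and V.~D. Milman, \emph{Extremal problems and isotropic positions of convex bodies}, Israel J. Math. 117 (2000).

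\bibitem[Har]{Har} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964).

\bibitem[Hub]{Hub} A. Huber, \emph{Zum potentialtheoretischen Aspekt der Alexandrowschen Fl\"achentheorie}, Comment. Math. Helv. 34 (1960).

\bibitem[IRV]{IRV} J. Itoh, J. Rouyer and C. V\^\i lcu, \emph{Moderate smoothness of most Alexandrov surfaces}, arXiv:1308.3862.

\bibitem[Kap]{Kap} V. Kapovitch, \emph{Perelman's stability theorem}, Surv. Differ. Geom. 11, Int. Press, 2007.

\bibitem[LMM]{LMM} L.~G. Lewis, J.~P. May and J. McClure, \emph{Ordinary $RO(G)$-graded cohomology}, Bull. Amer. Math. Soc. 4 (1981), 208--212.

\bibitem[Mum]{Mum} D. Mumford, \emph{A remark on Mahler's compactness theorem}, Proc. Amer. Math. Soc. 28 (1971).

\bibitem[Nav]{Nav} D. Navarro, \emph{Contractibility of moduli spaces of RCD(0,2)-structures}, arXiv:2202.06659.

\bibitem[Oli]{Oli} R. Oliver, \emph{A proof of the Conner conjecture}, Ann. of Math. 103 (1976).

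\bibitem[Res]{Res} Yu.~G. Reshetnyak, \emph{Two-dimensional manifolds of bounded curvature}, Geometry IV, Encyclopaedia Math. Sci. 70, Springer, 1993.

\bibitem[RV]{RV} J. Rouyer and C. V\^\i lcu, \emph{The connected components of the space of Alexandrov surfaces}, arXiv:1310.8491.

\bibitem[Sch]{Sch} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem[SST]{SST} K. Shiohama, T. Shioya and M. Tanaka, \emph{The geometry of total curvature on complete open surfaces}, Cambridge Univ. Press, 2003.

\bibitem[To1]{To1} H. Toru\'nczyk, \emph{Concerning locally homotopy negligible sets and characterization of $l_2$-manifolds}, Fund. Math. 101 (1978).

\bibitem[To2]{To2} H. Toru\'nczyk, \emph{On CE-images of the Hilbert cube and characterization of $Q$-manifolds}, Fund. Math. 106 (1980).

\bibitem[TW]{TW} H. Toru\'nczyk and J.~E. West, \emph{The fine structure of $S^1/S^1$; a $Q$-manifold hyperspace localization of the integers}, Proc. Internat. Conf. on Geometric Topology, PWN, Warsaw, 1980.

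\bibitem[Tro]{Tro} M. Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. 324 (1991).

\bibitem[Wes]{Wes} J.~E. West, \emph{Open problems in infinite dimensional topology}, Open problems in topology, North-Holland, 1990.

\end{thebibliography}

\end{document}
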